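\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\hG}{\widehat G}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sat}{\mathcal S}
\newcommand{\HH}{\mathbf H}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\tb}{\mathbin{\widetilde\boxtimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
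\DeclareMathOperator{\re}{re}

\begin{document}
\title[Elliptic Arthur parameters at Iwahori level]{Cusp forms of Iwahori level over function fields have elliptic Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\Fq$. Let $\ell\nmid q$ be a prime and $G$ a split connected reductive group.

V.~Lafforgue \cite{VL} decomposed the space of cusp forms for $G$ according to global Langlands parameters. He conjectured that the parameters which occur come from elliptic Arthur parameters. This article proves the conjecture for all cusp forms fixed at every place by an Iwahori subgroup. There is no hypothesis on the characteristic or on the number of ramified places, and no hypothesis of temperedness or genericity.

Neither the Arthur--Selberg trace formula nor the geometric Langlands equivalence is used. The main ingredients are
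\begin{itemize}
\item the hard Lefschetz theorem for the determinant line bundle,
\item Gaitsgory's central sheaves on the affine flag variety,
\item translation functors for reductive Lie algebras.
\end{itemize}

\subsection{Statement of the main theorem}
Fix $q^{1/2}\in\Ql$, a lattice $\Xi\subset Z_G(F)\backslash Z_G(\mathbb A)$, a Borel subgroup $B$, and a reduced finite subscheme $N\subset X$. Let $K\subset G(\mathbb O)$ be the inverse image of $B(\OO_N)$. Taking $K$-invariants in \cite[Th\'eor\`eme 0.1]{VL} gives
\begin{equation}\label{dec}
C_c^{\rm cusp}(G(F)\backslash G(\mathbb A)/K\Xi,\Ql)=\bigoplus_\sigma\mathfrak H_\sigma .
\end{equation}
Here $\sigma$ runs through conjugacy classes of continuous semisimple morphisms $\mathrm{Gal}(\overline F/F)\to\hG(\Ql)$ unramified outside $N$. At $x\notin N$, the Hecke operator attached to a representation $W$ of $\hG$ acts on $\mathfrak H_\sigma$ by $\tr(\sigma(\Fr_x),W)$.

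An \emph{Arthur parameter} is a morphism $\psi:\mathrm{Gal}(\overline F/F)\times SL_2\to\hG$, algebraic on $SL_2$, whose restriction to the first factor is continuous, almost everywhere unramified and pure of weight $0$. It is \emph{elliptic} if its centralizer is finite modulo $Z(\hG)$. Put
\[\sigma_\psi(\gamma)=\psi\big(\gamma,\mathrm{diag}(|\gamma|^{1/2},|\gamma|^{-1/2})\big).\]

\begin{thm}\label{main}
Every $\sigma$ with $\mathfrak H_\sigma\neq0$ in \eqref{dec} is $\sigma_\psi$ for an elliptic Arthur parameter $\psi$, unique up to conjugacy. Thus \eqref{dec} is a decomposition indexed by elliptic Arthur parameters.
\end{thm}

If one Satake parameter is tempered, purity forces $\psi$ to be trivial on $SL_2$. Hence:

\begin{cor}
If $\mathfrak H_\sigma\ne0$ in \eqref{dec} and $\sigma(\Fr_x)$ is tempered for one $x\notin N$, then the centralizer of $\sigma$ is finite modulo $Z(\hG)$. In particular $\sigma$ factors through no proper parabolic subgroup.
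\end{cor}

\subsection{Idea of the proof}
A cusp form $h$ defines a linear form on traces of Frobenius of perverse sheaves. We find a semisimple category $\A$ of such sheaves on which this form is nonzero, and on which Hecke functors act through $\Rep(S)$. Here $S$ is the centralizer of a geometric Arthur parameter.

When the point of modification runs through $X$, the determinant line bundle has a degree. This degree is an operator, and it attaches to the simple objects of $\A$ infinitesimal characters for $\mathrm{Lie}(S)$. Hard Lefschetz bounds these characters for the sheaves meeting the support of $h$, so there are finitely many such sheaves. By the translation principle, a finitely supported linear form can be a Hecke eigenvector only if its parameter is elliptic.

Hard Lefschetz concerns rational classes, whereas the degree is $\ell$-adic. The delicate step is to prove, in spite of the ramification, that the trace of the degree is rational.

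\subsection{Further remarks}
Theorem \ref{main} falls short of \cite[Conjecture 12.7]{VL}, which allows any level and nonsplit groups. The hypothesis on the level gives the tameness used in Chapter~\ref{detect}. More seriously, it gives the central functor used from Chapter~\ref{param} on, for which I have no substitute at deeper level.

\subsection{Relation to earlier work}
The case of $GL_r$ is due to Drinfeld and L.~Lafforgue \cite{LL}. For $N=\emptyset$, ellipticity was proved by Gaitsgory, V.~Lafforgue and Raskin \cite{GLR}. Their proof rests on the restricted geometric Langlands equivalence, which is available under hypotheses on the characteristic. For split semisimple $G$ and any level, the preprints \cite{O1,O2} construct $\psi$ but do not prove that it is elliptic; they are not used here. Earlier bounds under local hypotheses are in \cite{ST,CH}.

Several techniques are borrowed.
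\begin{itemize}
\item Hecke-lisse sheaves, and their relation to unramified automorphic functions, come from \cite{AGKRRV}. Chapter~\ref{detect} passes from functions to sheaves in the manner of \cite{FGV}, and adapts Xue's lissity argument \cite{Xu}.
\item Chapter~\ref{param} is modelled on the theory of cells \cite{Lu,Be} and on Drinfeld's construction of a spectral action, explained in \cite{LZ}.
\item The class $\xi$ below underlies the derived Satake equivalence \cite{BF}. Its commutator with Hecke functors also appears in Zeyu Wang's work on diagonal cycles on shtukas.
\item The splittings are those of Deligne \cite{De2}.
\end{itemize}

\subsection{Plan of the article}
Chapter~\ref{red} reduces the theorem to a numerical statement. Chapters \ref{hecke} and \ref{linear} are preliminary. Chapters \ref{detect} and \ref{param} construct $\A$. Chapters \ref{degree} and \ref{rational} study the degree. Chapter~\ref{finite} proves finiteness, and Chapter~\ref{end} concludes.

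\subsection{Notation and conventions}
Put $U=X\smallsetminus N$, with inclusion $j$. Fix a geometric point $y$ of $U$, and let $\pi$ be the geometric fundamental group at $y$. Fix $\Ql\simeq\mathbb C$.

Unless Weil structures are mentioned, geometry is over $\overline{\mathbb F}_q$ and Tate twists are omitted. Satake sheaves are normalized relative to the curve factors. A \emph{simple sheaf} is an irreducible perverse sheaf admitting a Weil structure over some finite field; this can be chosen pure by \cite[VII]{LL}. A \emph{semisimple complex} is a bounded, locally finite sum of shifts of simple sheaves. The theory of weights, the decomposition theorem and relative hard Lefschetz \cite{BBD,Su} are used freely.

\section{Reduction to a statement on Hecke eigenvalues}\label{red}

For a semisimple Galois representation $\rho$, let $m_i(\rho)$ be the multiplicity of $|\cdot|^i$ in $\rho$.

\begin{thm}\label{core}
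Suppose $G$ is simply connected and almost simple. Let $T_x$ be the Hecke operator of the adjoint representation of $\hG$. Let $h\neq0$ be a $K$-invariant cusp form. Let $\rho$ be a tame semisimple lisse sheaf on $U$, of rank $\dim G$, with $T_xh=\tr(\Fr_x,\rho)h$ for all $x\in|U|$. Then $m_0(\rho)=m_1(\rho)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{core}]
The local parametrization of \cite{GL} is compatible with the global one and with parabolic induction. Iwahori-spherical representations are subquotients of unramified principal series. So parameters of cusp forms of Iwahori level are tame.

Take $0\ne h\in\mathfrak H_\sigma$ and $g$ with $h(g)\ne0$. Let $G_i$ be a simple factor of $G^{\rm sc}$. The function $x\mapsto h(xg)$ is a nonzero cusp form on $G_i(\mathbb A)$, fixed by a product of parahoric subgroups. After a translation and an enlargement of $N$, Theorem \ref{core} applies to it, with $\rho$ the corresponding summand of $\Ad\sigma$.

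Let $\mathfrak h_i$ be the $|\cdot|^i$-eigenspace of $\sigma$ in $\mathrm{Lie}(\hG^{\rm der})$. We get $\dim\mathfrak h_0=\dim\mathfrak h_1$. The space $\mathfrak h_1$ consists of nilpotent elements, and the centralizer of $\sigma$ has finitely many orbits in it (Richardson, Vinberg). A point $e$ of the open orbit therefore has finite stabilizer modulo $Z(\hG)$.

As $\sigma$ is semisimple, $e$ extends to an $\mathfrak{sl}_2$-triple in $\mathfrak h_1\times\mathfrak h_0\times\mathfrak h_{-1}$. This defines $\psi$ with $\sigma=\sigma_\psi$, whose centralizer is finite modulo $Z(\hG)$. Purity and uniqueness follow by \cite[\S12.2.2 and Remarque 12.6]{VL}.
\end{proof}

From now on we are in the situation of Theorem \ref{core}, and we may assume $N\neq\emptyset$. Write $\g=\mathrm{Lie}(\hG)$, write $V$ for $\g$ viewed as a representation, and put $n=\dim V$. The representation $V$ is self-dual, has trivial determinant and generates $\Rep(\hG)$.

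\section{Hecke functors and the determinant class}\label{hecke}

\subsection{Kernels}
Let $Y$ be the stack of $G$-torsors on $X$ with a $B$-reduction along $N$. Thus $h$ is a finitely supported function on $Y(\Fq)$. For $W\in\Rep(\hG)$ the Satake sheaf $\Sat_W$ defines $H_W:D(Y)\to D(Y\times U)$. Its fibre at $y$ is $H_{W,y}$.

Let $\mathrm{Hk}$ classify $x\in X$, two points of $Y$ (source and target), and an isomorphism between them outside $x\cup N$. The target and $x$ give an ind-projective map to $Y\times X$. Its fibre is $\mathrm{Gr}_x\times\prod_{v\in N}\mathrm{Fl}_v$ for $x\in U$, and $\prod_v\mathrm{Fl}_v$ for $x\in N$. An equivariant complex $\K$ on this family is a \emph{kernel}. We write $\K*P$ for the direct image of the twisted product $\K\tb P$.

Likewise a simple Iwahori-equivariant sheaf $d$ on $\prod_v\mathrm{Fl}_v$, called a \emph{local kernel}, gives an endofunctor $d*$ of $D(Y)$. It commutes with the $H_W$, and has a two-sided adjoint $d^\vee*$.

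We use the following results of \cite{Ga,AB}. Nearby cycles at $v\in N$ give a central tensor functor $W\mapsto Z_W$ to equivariant perverse sheaves on $\mathrm{Fl}_v$. Convolution with $Z_W$ is exact on these sheaves. The monodromy is unipotent. Its logarithm $\nu_W$ is a tensor derivation compatible with the central structure. By proper base change, the nearby cycles of $H_WP$ at $v$ are $Z_W*P$.

\subsection{The class $\xi$}
Let $J=(J_v)_{v\in N}$ be a family of proper subsets of the simple affine reflections. Let $Y\to Y_J$ be the map to the corresponding stack of parahoric torsors.

Start from the inverse determinant of cohomology of the adjoint bundle. Twisting it by line bundles attached to the $B$-reductions, we get $\mathcal L_J\in\mathrm{Pic}(Y_J)_\Q$ which is ample on each partial affine flag variety. Let $\mathrm{Hk}_J\to Y\times X$ be obtained from $\mathrm{Hk}$ by keeping only the image of the source in $Y_J$. Then
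\[\xi=c_1(\mathcal L_J(\text{source}))-c_1(\mathcal L_J(\text{target}))\]
is ample on $\mathrm{Hk}_J$ relative to $Y\times X$.

The locus where $x\in U$ and there is no modification at $N$ is the usual Hecke stack of $Y$. There $\xi$ does not depend on $J$, and gives $\xi_W:H_W\to H_W[2]$.

On $H_WH_{W'}\simeq H_{W'}H_W$ the first leg has two classes, $\xi_1^\out$ and $\xi_1^\inn$, according as $H_W$ is applied last or first. So does the second leg. The classes $\xi_1^\inn$ and $\xi_2^\out$ commute, and the total class is $\xi_1^\inn+\xi_2^\out=\xi_1^\out+\xi_2^\inn$.

\begin{lem}\label{comm}
There is a nonzero rational multiple $\Omega\in\g\otimes\g$ of the Casimir tensor such that $\xi_1^\out-\xi_1^\inn$ is the composite of restriction to the diagonal of $U^2$, the action of $\Omega$ on $W\otimes W'$, and the Gysin map. This remains true if the first kernel is extended over $X$.
\end{lem}
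\begin{proof}
The two line bundles are canonically identified off the diagonal, so the difference is a class with supports. Satake sheaves are locally acyclic over $U^2$. So this class is an endomorphism of $\Sat_{W\otimes W'}$, that is, of $W\otimes W'$. It is natural, and it is a derivation in each variable because relative determinants are multiplicative. Hence it comes from $(\g\otimes\g)^{\hG}$.

On the highest component it can be computed on bundles induced from a maximal torus. For a line bundle $\mathcal M$ on $X$, the mixed difference of $\det R\Gamma(\mathcal M(ax+bx'))$ is $\OO(\pm ab\,\Delta)$. So the value on highest weights $\lambda,\lambda'$ is $\pm\sum_\alpha\alpha(\lambda)\alpha(\lambda')$.
\end{proof}

\subsection{Covariants}
A \emph{covariant} $p:W\to W'$ is an equivariant polynomial map $\g\to\Hom(W,W')$. When all legs are fixed at $y$, Lemma \ref{comm} gives $\xi^\inn=\xi^\out$. So $\xi$ is a tensor derivation compatible with the symmetry, and can be substituted in homogeneous covariants:
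\[p(\xi):H_{W,y}\to H_{W',y}[2\deg p].\]
In the same way we get $p(\nu):Z_W\to Z_{W'}$.

\begin{lem}\label{quasi}
Let $I\subset\OO(\g)$ be an invariant prime ideal and $p:W\to W'$ a covariant. There are covariants $w:\mathbf 1\to W_0$ and $p':W'\to W\otimes W_0$ with
\[w\not\equiv0,\qquad (p\otimes1)\,p'\,p\equiv p\otimes w\pmod I.\]
They may be taken homogeneous if $p$ and $I$ are.
\end{lem}
\begin{proof}
Choose a generalized inverse of $p$ over the fraction field of $\OO(\g)/I$ and clear denominators. This gives a non-equivariant solution of $pp'p\equiv wp$ with $w\notin I$. Take for $W_0^*$ a finite-dimensional invariant space of solutions containing it.
\end{proof}

\section{Two lemmas of linear algebra}\label{linear}

\begin{lem}\label{slice}
Let $M$ be finite-dimensional, with an increasing filtration and an endomorphism $\xi$ such that $\xi M_{\le k}\subset M_{\le k+2}$. Suppose $e=\gr\xi$ satisfies hard Lefschetz, and let $e^-$ be the dual operator.

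There is a unique splitting in which $\xi-e$ commutes with $e^-$, and it is functorial. If $\xi$ and $e$ have the same Jordan type, then $\xi=e$ in this splitting.
\end{lem}
\begin{proof}
In $\End(\gr M)$, the part of weight $k\le1$ is the direct sum of $\ker\ad e^-$ and the isomorphic image under $\ad e$ of the part of weight $k-2$. This gives existence and uniqueness by descending induction on $k$. Functoriality follows from uniqueness, applied to direct sums. Finally, the Slodowy slice $e+\ker\ad e^-$ meets the orbit of $e$ only at $e$.
\end{proof}

Now let $M=M^0\supset M^1\supset M^2\supset0$; we call the index the \emph{level}. A filtered endomorphism $\xi$ has \emph{defect} $A:\gr^0\to\gr^2$ if $\xi=\gr\xi+A$ in some splitting.

\begin{lem}\label{defect}
(a) A defect, if it exists, is unique modulo $[\gr\xi,\Hom(\gr^0,\gr^2)]$.

(b) Let $\xi_1,\xi_2$ commute and have defects $A$ and $0$. Suppose the $e_i=\gr\xi_i$ extend to an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$. Then in some splitting
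\[\xi_2=e_2,\qquad \xi_1=e_1+A^\flat,\]
where $A^\flat$ is the projection of $A$ on $\ker\ad e_1^-$ along $\mathrm{im}\ad e_1$.
\end{lem}
\begin{proof}
(a) Let $1+u_1+u_2$ be a change of splitting, with $u_i$ raising the level by $i$. If it creates no term of level one, then $u_1$ commutes with $\gr\xi$. It then changes $A$ by $[u_2,\gr\xi]$.

(b) Start from a splitting with $\xi_2=e_2$, and write $\xi_1=e_1+A_1+A_2$. Both $A_i$ lie in $\ker\ad e_2$, which is a module for the first $\mathfrak{sl}_2$. Since $\xi_1$ has a defect, $A_1\in\mathrm{im}\ad e_1$. Conjugating within the centralizer of $e_2$, we can therefore kill $A_1$ and then bring $A_2$ into $\ker\ad e_1^-$. Now apply (a).
\end{proof}

We apply these lemmas to semisimple perverse sheaves, one multiplicity space at a time.

\section{Cusp forms are detected by Hecke-lisse sheaves}\label{detect}

A simple sheaf $P$ on $Y$ is \emph{Hecke-lisse} if $H_VP$ is a sum of shifts of sheaves $P'\boxtimes L$ with $L$ lisse on $U$. Then the same holds for every $H_WP$, and the constituents of $H_{W,y}P$ and of $d*P$ are Hecke-lisse.

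For a Weil complex $C$ with trace function $t_C$, put
\[h(C)=\sum_{b\in Y(\Fq)}\frac{h(b)\,t_C(b)}{|\mathrm{Aut}\,b|}.\]
For $P$ simple, $h(P)\ne0$ means that $P$ has a Weil structure over $\Fq$ for which this sum is nonzero.

\begin{prop}\label{exists}
There is a Hecke-lisse $P$ with $h(P)\neq0$.
\end{prop}

\subsection{Isolating the geometric monodromy}
A \emph{test} $a$ consists of a Deligne--Mumford stack $Z$ of finite type over $\Fq$, a finite \'etale map $Z'\to Z$, a map $Z'\to U$, and a Weil complex $\mathcal C$ on $Z$. For a lisse Weil sheaf $\rho'$ on $U_{\mathbb F_{q^m}}$, put
\[a_m(\rho')=\tr\big(\Fr^m,R\Gamma_c(Z,\mathcal C\otimes\rho'^{\otimes Z'/Z})\big).\]
Here $\rho'^{\otimes Z'/Z}$ is the tensor induction.

Replacing $\rho'$ by $H_V$, with legs indexed by $Z'$, gives a functor on Weil complexes on $Y$. On trace functions over $\mathbb F_{q^m}$ it acts by the spherical Hecke operator whose eigenvalue at a parameter $\sigma'$ is $a_m(\Ad\sigma')$.

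Tests are closed under sums, differences and products. They include the constants $c^m$. Taking $Z=[U^i/\mathfrak S_i]$, they include the coefficients of $L(E^*\otimes\rho',t)$ for fixed $E$.

\begin{lem}\label{test}
Let $\rho$ be any tame semisimple lisse Weil sheaf on $U$. There is a test $a$ with $a_1(\rho)\ne0$ and the following property. For all $m$ and all tame semisimple $\rho'$ of the same rank, $a_m(\rho')=0$ unless every geometric constituent of $\rho'$ occurs in $\rho$.
\end{lem}
\begin{proof}
Suppose first that the constituents of $\rho$ are geometrically irreducible. By induction on the rank, we construct $a$ as a polynomial in coefficients of $L$-functions. Take $a=1$ in rank zero.

Write $\rho=E\oplus\rho_1$ with $E$ irreducible of maximal weight, and let $a'$ work for $\rho_1$. Let $E_z$ be the twist of $E$ by $z^{\deg}$. Since $L$-functions are multiplicative, $a'$ can be evaluated on virtual sheaves, and
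\[a'_m(\rho'-E_z)=\sum_kb_{k,m}(\rho')z^k\]
for finitely many tests $b_k$. Write
\[L(E^*\otimes\rho'(1),t)=\sum_i l_it^i=\frac{\det(1-t\,\Fr^m,H^1_c(U,E^*\otimes\rho'(1)))}{\det(1-t\,\Fr^m,\Hom_\pi(E,\rho'))}.\]
By tameness, the numerator has degree at most some $i_0$ independent of $m$ and $\rho'$. Put $a^{(i)}=\sum_kb_kl_{i+k}$, with $i>i_0$.

If the eigenvalues $z$ in the denominator are distinct, partial fractions show that $a^{(i)}_m(\rho')$ is a linear combination of the numbers $a'_m(\rho'-E_z)$. Each $E_z$ is a summand of $\rho'$, so the required vanishing follows by induction. The general case follows by Zariski density, on twisting the constituents of $\rho'$ independently.

For $m=1$ and $\rho'=\rho$, the group $H^1_c$ has weights $\le-1$. So the $L$-function has a pole at $t=1$. Up to a Laurent polynomial, $\sum_ia_1^{(i)}(\rho)t^i$ is its product with $a'_1(\rho-E_{1/t})$. The latter factor is nonzero at $t=1$. Hence $a_1^{(i)}(\rho)\neq0$ for infinitely many $i$.

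In general, the constituents become geometrically irreducible over some $\mathbb F_{q^r}$. Take a test over that field. Replace $Z$ by its Weil restriction to $\Fq$ and $\mathcal C$ by its tensor induction. The new value over $\mathbb F_{q^m}$ is the product of the old values over the factors of $\mathbb F_{q^r}\otimes\mathbb F_{q^m}$. Both properties follow, since the set of geometric constituents of $\rho$ is stable under Frobenius.
\end{proof}

\subsection{From functions to sheaves}
\begin{lem}\label{product}
Let $D$ be a variety over $\Fq$, and $\mathcal Q$ a finite Frobenius-stable set of simple sheaves on $D$. Let $\kappa$ be a locally finite virtual Weil perverse sheaf on $Y\times D$. Suppose that for all $m$ and all $b\in Y(\mathbb F_{q^m})$, the function $t_\kappa(b,\cdot)$ is a linear combination of trace functions of members of $\mathcal Q$. Then every geometric constituent of $\kappa$ is $P\boxtimes Q$ with $Q\in\mathcal Q$.
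\end{lem}
\begin{proof}
Restricting to a quasi-compact open and adding level structure, we may assume that $Y$ is a variety. After removing the terms of the stated form, we must show that $\kappa=0$.

Write $t_\kappa=\sum_ic_i(m)t_{R_i}$ over $\mathbb F_{q^m}$. Here the $R_i$ are the geometric constituents fixed by $\Fr^m$, with Weil structures of weight $0$. By \cite[\S\S1.7--1.8]{Ka}, trace functions of distinct simple sheaves of weight $0$ are orthonormal up to $O(q^{-m/2})$, and $\overline{t_Q}=t_{\mathbb DQ}$.

The complex $\mathrm{pr}_{Y!}(R_i\otimes\mathbb DQ)$ has weights $\le0$. It lies in perverse degrees $\le-1$, because $\Hom(R_i,P\boxtimes Q[k])=0$ for $P$ simple and $k\le0$. So its trace function has norm $O(q^{-m/2})$.

The hypothesis now gives $\|t_\kappa\|=O(q^{-m/2})\|c(m)\|$, whereas $\|t_\kappa\|=(1+o(1))\|c(m)\|$. Thus $t_\kappa=0$ for all large $m$, and $\kappa=0$.
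\end{proof}

\begin{proof}[Proof of Proposition \ref{exists}]
Choose $b$ with $h(b)\ne0$. Apply the functor given by Lemma \ref{test} to $b_!\Ql$. We get a Weil complex $C$ with $h(C)=a_1(\rho)h(b)\ne0$.

Let $s:U^n\to U^{(n)}$ be the quotient by $\mathfrak S_n$. Let $\Lambda(C)$ be the sign component of $s_*(H_V\cdots H_VC)$, on $Y\times U^{(n)}$. Since $\wedge^nV=\mathbf1$, its restriction to the small diagonal is $C\boxtimes\Ql$. At a divisor $x\in U^{(n)}(\mathbb F_{q^m})$, the functor $\Lambda$ acts by a Hecke operator. Its eigenvalue at $\sigma'$ is the trace at $x$ of the sign component of $s_*(\Ad\sigma')^{\boxtimes n}$.

By the spectral decomposition \cite{MW}, a Hecke operator vanishes on compactly supported functions if it vanishes on the Eisenstein series attached to all cuspidal data. By \cite{VL,GL} for the Levi subgroups, these have tame semisimple parameters $\sigma'$. So Lemma \ref{test} shows that $\Lambda(C)$ satisfies the hypothesis of Lemma \ref{product}. We take for $\mathcal Q$ the constituents of $s_*\rho^{\boxtimes n}$.

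For $P$ simple, choose an $\mathfrak S_n$-equivariant decomposition
\[H_V\cdots H_VP=\Pi\oplus\Pi',\]
where $\Pi$ collects the summands $P'[i]\boxtimes L$ with $L$ lisse on $U^n$. The complexes $s_*\Pi$ and $s_*\Pi'$ have no common constituent, and no constituent of $s_*\Pi'$ is $P'\boxtimes Q$ with $Q\in\mathcal Q$.

On the small diagonal, the irreducible summand $P\boxtimes\Ql$ lies either in $\Pi$ or in $\Pi'$. Call $P$ \emph{good} in the first case. By Lemma \ref{product}, the contributions of the $\Pi'$ to the class of $\Lambda(C)$ add up to zero. Restricting to the small diagonal, we see that the class of $C$ involves only good sheaves. So some good $P$ has $h(P)\neq0$.

It remains to show that a good $P$ is Hecke-lisse. The map $\mathbf1\to V^{\otimes(n-1)}\otimes V$ factors through $\Pi$. There is a contraction $V\otimes V^{\otimes(n-1)}\to\mathbf1$ which together with it gives the identity of $V$. Put a new leg and the first $n-1$ legs at $x$, and the last leg at $x'$. The contraction gives a morphism
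\[H_{V,x}\big(\Pi(x,\dots,x,x')\big)\longrightarrow H_{V,x'}P\quad\text{on }Y\times U^2,\]
which is split surjective on $x=x'$.

Its source is a sum of shifts of sheaves $R'(\cdot,x)\otimes L(x,x')$, with $R'$ simple and $L$ lisse. These remain shifted perverse on $x=x'$. Therefore each constituent $R(\cdot,x')$ of the target is a quotient of one of them. Fixing a general $x$ shows that $R$ is the external product of a simple sheaf and a lisse sheaf.
\end{proof}

\section{The Arthur parameter of a sheaf}\label{param}

\subsection{The category $\A$}
Let $P$ be Hecke-lisse. Its \emph{descendants} are the sheaves obtained by repeatedly applying functors $H_{W,y}$ or $d*$ and taking constituents.

For a covariant $p:\mathbf1\to W$, the target of $p(\xi)_P$ is semisimple. So this map is either zero on perverse cohomology or split injective. The coefficients of the covariants of the first kind span an invariant ideal $I(P)\subset\OO(\g)$. A product of two covariants of the second kind is of the second kind. As $\hG$ is connected, $I(P)$ is therefore prime. Split injectivity passes to descendants $P'$, so $I(P')\subset I(P)$.

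Using $\nu$ in place of $\xi$, we get ideals $I_v(P)$ for $v\in N$ with the same properties. As $\nu$ is nilpotent, they define closures of nilpotent orbits.

Among the Hecke-lisse sheaves with $h(P_0)\neq0$, choose one for which the sum of the heights of $I=I(P_0)$ and of the $I_v=I_v(P_0)$ is minimal. Only descendants of $P_0$ will occur from now on.

Call such a sheaf \emph{null} if $h$ vanishes on all its descendants. Null sheaves are stable under descendants and Frobenius. By minimality, every non-null $P$ has $I(P)=I$ and $I_v(P)=I_v$.

Let $\A$ be the category of sums of non-null sheaves. For a complex $C$, let $\HH(C)$ be its total perverse cohomology modulo null sheaves. If $C$ is semisimple, this is a graded object of $\A$.

\begin{lem}\label{strict}
Let $P\in\A$ be simple. Let $\Phi$ be an additive functor from semisimple complexes to graded objects of $\A$, commuting with shifts and locally finite sums. Suppose $\Phi(p(\xi)_P)=0$ for every covariant $p$ with coefficients in $I$.

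Then the filtration of $\Phi(H_{W,y}P)$ induced by perverse truncation of $H_{W,y}P$ has a unique splitting in which $\xi_W$ is homogeneous of degree $2$. Natural endomorphisms of $\Phi$ preserve this splitting.
\end{lem}
\begin{proof}
By hard Lefschetz and Lemma \ref{slice}, it suffices to show that $\Phi(\xi_W^k)$ and its associated graded have the same rank, for each $k$.

Apply Lemma \ref{quasi} to $x\mapsto x^k\in\End W$. The map $w(\xi)_P$ has a retraction $r$. Put $u=H_{W,y}(r)\,p'(\xi)$. As $\xi_W$ commutes with $H_{W,y}(r)$, we get
\[\Phi(\xi_W^k\,u\,\xi_W^k)=\Phi(\xi_W^k).\]
The same holds for $\HH$ in place of $\Phi$. So $\Phi(\xi_W^ku)$ is a filtered idempotent with the same image as $\Phi(\xi_W^k)$, and its associated graded has the same image as $\gr\Phi(\xi_W^k)$. A filtered idempotent and its associated graded have equal ranks.
\end{proof}

\subsection{The action of $\Rep(S)$}
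\begin{prop}\label{action}
There is a morphism $\varphi:\pi\times SL_2\to\hG$, continuous and semisimple on $\pi$, with the following property. Its centralizer $S$ has an action $\star$ of $\Rep(S)$ on $\A$ such that, for $P\in\A$,
\[\HH(H_{W_1,y}\cdots H_{W_r,y}P)=(W_1\otimes\dots\otimes W_r)\star P.\]
On the $i$-th leg, monodromy acts through $\varphi|_\pi$, and $\xi_i$ acts through $e=d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The perverse degree is the weight of the diagonal torus of $SL_2$.
\end{prop}
\begin{proof}
Apply Lemma \ref{strict} to $\Phi=\HH\,H_{W_1,y}\cdots H_{W_{r-1},y}$ and use induction. This identifies the left side with the iterate of the functors $\HH H_{W_i,y}$. It gives a $\mathbb Z^r$-grading refining the degree, such that $\xi_i$ satisfies hard Lefschetz for the $i$-th grading and preserves the others.

Such a grading is unique. Indeed the $i$-th grading splits the monodromy filtration of $\xi_i$, and each piece is the intersection of steps of these filtrations in a given total degree. So the grading is compatible with permutation and fusion of legs, and with monodromy.

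We obtain actions of $\Gamma^r$, where $\Gamma=\pi\times SL_2$, compatible with all maps between sets of legs. As in \cite{LZ}, these compatibilities allow equivariant maps $\Hom(\Gamma,\hG)\to\Hom(W,W')$ to be substituted, just as covariants were above. Here $\Hom(\Gamma,\hG)$ is the affine scheme of morphisms of abstract groups. As before, each simple $P$ defines an invariant prime ideal, which decreases along descendants.

On the $P$-isotypic part of $\HH(H_{V,y}H_{V,y}P)$, the group $\Gamma$ acts through a reductive algebraic group $\Gamma'$. So the prime ideal cuts out an irreducible invariant subvariety of $\Hom(\Gamma',\hG)$. The latter is a disjoint union of open and closed orbits. Hence the subvariety is a single orbit $\hG/S$, the same for all $P\in\A$.

Thus the equivariant vector bundles on $\hG/S$ act on $\A$, and they form $\Rep(S)$.
\end{proof}

By duality $\End(W\star P)=\Hom(P,(W^*\otimes W)\star P)$. So $\star$ preserves finite length, and we keep only objects of finite length in $\A$.

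We also record a consequence of hard Lefschetz. For a semisimple complex $C$, the monodromy filtration of $\xi_W$ satisfies
\begin{equation}\label{grM}
\gr\HH(H_{W,y}C)=W\star\HH(C),\quad\text{functorially in }C.
\end{equation}
Indeed, a morphism lying in a positive Ext group between simple summands induces a map which strictly raises the $W$-degree.

\section{The degree operator}\label{degree}

Fix $J$. Let $E$ be the sum of the distinct irreducible constituents of the local system $V_\varphi$. It is self-dual, with unipotent monodromy along $N$. Put $V_E=(V\otimes E)^\pi$.

For $P\in\A$, let $\mathcal G(P)$ be the middle extension of $(\Sat_V\otimes E)\tb P$ to $\mathrm{Hk}_J$. Let $K(P)$ be its direct image on $Y\times X$, and put
\[M(P)=\HH\,R\Gamma(X,K(P)).\]
A summand $P'[i]\boxtimes j_*L$ of $K(P)$ contributes $H^a(X,j_*L)$ to $M(P)$; give this level $a$. The other summands are supported on $Y\times N$; give them level $1$.

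If $\eta\in H^2(X)$ is the class of a point, the level filtration is $M\supset\ker\eta\supset\mathrm{im}\,\eta$. The operator $\eta$ identifies $\gr^0=V_E\star P$ with $\gr^2$.

By relative hard Lefschetz over $Y\times X$, Lemma \ref{slice} applies to the filtration by degree minus level. In the resulting splitting, the term of level one in $\xi-e$ has weight $1$ and commutes with $e^-$. So it vanishes, and
\begin{equation}\label{mu}
\xi=e+\mu_P\,\eta,
\end{equation}
where $\mu_P\in\End(V_E\star P)$ commutes with $SL_2$.

The operator $\mu_P$ is natural in $P$ and commutes with $\End E$. So we may also regard it as an endomorphism of $V\star P$ commuting with $\pi\times SL_2$.

Let $\s=\mathrm{Lie}(S)$, and let $\Omega_\s\in\s\otimes\s$ be the orthogonal projection of $\Omega$.

\begin{prop}\label{shift}
For $W\in\Rep(S)$ we have $\mu_{W\star P}=\mu_P+\Omega_\s$ on $(V\otimes W)\star P$.
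\end{prop}
\begin{proof}
We may assume that $W\in\Rep(\hG)$ and that $P$ is simple. For a local kernel $d$, put
\[\K(d)=j_{!*}\big((\Sat_V\otimes E)\boxtimes d\big).\]
Let $\mathcal X=R\Gamma(X,\K(\mathbf1)*-)$, where $\mathbf1$ is the unit kernel. By the decomposition theorem for $\mathrm{Hk}\to\mathrm{Hk}_J$, the complex $\mathcal XP$ is the sum of $R\Gamma(X,K(P))$ and a $\xi$-stable summand of level $1$. So $\xi$ has defect $\mu_P\eta$ on $\HH\mathcal XP$.

Consider
\[M=\HH(\mathcal XH_{W,y}P)=\HH(H_{W,y}\mathcal XP),\]
filtered by $\ker\eta$ and $\mathrm{im}\,\eta$. Leg $1$ is that of $\mathcal X$, and leg $2$ is that of $W$.

Decomposing $H_{W,y}P$ shows that $\xi_1^\out$ has defect $\mu_{W\star P}\eta$. Another decomposition changes this by terms which commute with $e_1$ and have positive weight for the first $\mathfrak{sl}_2$; such terms lie in $\mathrm{im}\ad e_1$. Decomposing $\mathcal XP$ shows that $\xi_2^\out$ has defect $0$.

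By Lemma \ref{comm}, $\xi_1^\inn=\xi_1^\out-\overline\Omega\eta$, where $\overline\Omega$ is the projection of $\Omega$ on $\g^\pi\otimes\g^\pi$. In particular inner and outer classes agree on $\gr M$. So Lemma \ref{strict} applies to $\Phi=\gr\HH\mathcal X$, and $e_1,e_2$ extend to an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ on $\gr M$. On $\gr^0$ it is the action of Proposition \ref{action}.

Lemma \ref{defect}(b) now gives a splitting with
\begin{equation}\label{two}
\xi_2^\out=e_2,\qquad\xi_1^\inn=e_1+(\mu_{W\star P}-\overline\Omega{}^\flat)\,\eta.
\end{equation}
Pass to the associated graded for the monodromy filtration of $e_2$. This replaces $\overline\Omega{}^\flat$ by its part of weight zero, which is $\Omega_\s$. By \eqref{grM} the result is $W\star\HH\mathcal XP$, whose defect is $\mu_P\eta$. Both defects commute with the first $\mathfrak{sl}_2$, so they are equal by Lemma \ref{defect}(a).
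\end{proof}

\section{Rationality of the trace of the degree}\label{rational}

\subsection{Removing the contribution of the ramified places}
Call a local kernel $d$ \emph{adapted} if, for each $v\in N$, we have $p(\nu)*d=0$ whenever $p$ has coefficients in $I_v$.

\begin{lem}\label{adapted}
There are a family $J$, an adapted $d$ supported on the product of the finite flag varieties of type $J_v$, and $P\in\A$ with $\HH(d*P)\neq0$.
\end{lem}
\begin{proof}
The points of $N$ can be treated successively, so fix $v$ and a simple $P\in\A$.

For $d$ simple and $p:\mathbf1\to W$, the map $p(\nu)*d$ is zero or injective. As $Z_W*$ is exact, the annihilator of $d$ in $\OO(\g)$ is prime. By centrality it is constant on two-sided cells.

Choose a finite equivariant free resolution of $\OO(\g)/I_v^k$, dualize it, and substitute $\nu$. This gives a complex $C_k$ of sheaves $Z_W$. Multiplication by $I_v^k$ is null-homotopic on it. So all constituents of its perverse cohomology are killed by $I_v$.

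Consider the equivariant $\OO(\g)$-module
\[\mathcal M=\bigoplus_{W\text{ irreducible}}\HH(Z_W*P)\otimes W^*.\]
It is killed by $I_v$. There are spectral sequences, of uniformly bounded width,
\[\mathrm{Ext}^a_{\OO(\g)}(\OO(\g)/I_v^k,\mathcal M)^{\hG}\Longrightarrow\HH(C_k*P).\]
In the limit over $k$, the left side is the invariant part of the local cohomology $H^a_{I_v}(\mathcal M)$. This is $P$ for $a=0$, and zero otherwise.

Hence $\HH(d*P)\ne0$ for a constituent $d$ of some $C_k$. Then every member of the two-sided cell of $d$ acts nontrivially on $\A$. Finally, every two-sided cell of an affine Weyl group meets a finite parabolic subgroup \cite[Theorem 4.8]{Lu}.
\end{proof}

\begin{lem}\label{noboundary}
If $d$ is adapted and $P\in\A$, then $\K(d)*P$ has no non-null summand supported on $Y\times N$.
\end{lem}
\begin{proof}
The nearby cycles of $\K(d)$ at $v$ are $\Psi=(Z_V*d)\otimes E_v$. The logarithm of their monodromy is $p(\nu)$, where $p(x)=x\otimes1+1\otimes\nu_E$. The fibre of $\K(d)$ at $v$ is $\Psi_0=\ker p(\nu)$.

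Apply Lemma \ref{quasi} to $p$ and $I_v$. Then $(w-p'p)(\nu)$ maps $\Psi$ into $Z_{W_0}*\Psi_0$, and restricts to $w(\nu)$ on $\Psi_0$.

The complex $\Psi_0*P$ is the fibre at $v$ of $\K(d)*P$, so it is semisimple. As $w\not\equiv0$ modulo $I_v$, the map $w(\nu)$ is injective on $\HH(\Psi_0*P)$. Hence $\HH(\Psi_0*P)\to\HH(\Psi*P)$ is injective. A summand supported at $v$ would lie in its kernel.
\end{proof}

\subsection{Computation on $X\times X$}
\begin{prop}\label{trace}
There are $J$ and a simple $P\in\A$ such that the partial trace $\tr_V(\mu_P)\in\End(P)=\Ql$ is rational.
\end{prop}
\begin{proof}
Take $J$, $d$ and $P_1$ as in Lemma \ref{adapted}. Since $d*P_1$ is a summand of $d*d^\vee*d*P_1$, the complex $d^\vee*d*P_1$ has a non-null constituent $P$.

Consider the two-step analogue of $\mathrm{Hk}_J$ over $Y\times X^2$. On it take the middle extension of $(\Sat_V\otimes E)\tb(\Sat_V\otimes E)\tb P$, and let $K_2$ be its direct image on $Y\times X^2$.

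By the decomposition theorem and the support condition on $d$, a shift of $K_2$ is a summand of $\K(d^\vee)*\K(d)*P_1$. By Lemma \ref{noboundary}, applied twice, its non-null summands are of the form $P'[i]\boxtimes j_*L\boxtimes j_*L'$.

Filter $M_2=\HH R\Gamma(X^2,K_2)$ by the cohomological degree on $X^2$, again called the level. The graded pieces are the sums of the
\[\gr^{a,b}=\big(H^a(X,j_*(V_\varphi\otimes E))\otimes H^b(X,j_*(V_\varphi\otimes E))\big)\star P\]
with $a+b$ fixed. The total class $\xi$ induces $e=e_1+e_2$ on them.

\emph{A linear form.} Restrict to the diagonal, and pair $V$ with $V$ and $E$ with $E$. Over $U$ this is a map on $\mathrm{Hk}_J$ to $P\boxtimes\Ql$, placed on the unit section. After normalization, its source has weights $\le0$ and its target is pure of weight $0$. So it extends over $X$ by \cite[5.1.15]{BBD}.

Integrating over $X$ gives $\varepsilon:M_2\to P$. We have $\varepsilon\xi=0$, because $\xi$ vanishes on the unit section. The form $\varepsilon$ kills levels $\ge3$. On level $2$ it is given by cup product and the pairings.

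\emph{A class of level two.} Let $s:P\to\gr^{0,0}$ correspond to the coevaluation $\mathbf1\to V\otimes V$ under the pairing of $E$. It is invariant under the diagonal $\mathfrak{sl}_2$.

On level $1$, the operator $e$ is bijective from weight $-1$ to weight $1$. So $s$ has a lift $\tilde s$, unique modulo level $2$, with $\xi\tilde s$ of level $\ge2$. The class $c$ of $\xi\tilde s$ in $\gr^2/e\gr^2$ is well defined and compatible with restriction to $X\times y$, $y\times X$ and $U^2$. Also $\varepsilon(c)=0$.

Over $X\times y$, the complex $K_2$ is $H_{V,y}K(P)\otimes E_y$, and $\xi=\xi_1^\inn+\xi_2^\out$. By \eqref{two} and Proposition \ref{shift},
\[c^{2,0}=(\mu_P+\Omega_\s-\overline\Omega{}^\flat)\,s\,\eta_1.\]
The formula for $c^{0,2}$ is symmetric.

Over $U^2$, both $\xi_i^\out$ have defect $0$. This follows from Lemma \ref{slice} as in \eqref{mu}, since the affine curve $U$ has no $H^2$. By Lemmas \ref{comm} and \ref{defect}(b), the restriction of $c$ is obtained by applying to $s$ the class of the diagonal with coefficient $-\Omega^\flat$.

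Here $\Omega^\flat\in\g^{e^-}\otimes\g^e$ is the canonical tensor of two local systems in duality. So this class of the diagonal is, up to sign, the image of the canonical tensor in
\[H^1(X,j_*\g^{e^-})\otimes H^1(X,j_*\g^e).\]
The restriction $H^1(X,j_*L)\to H^1(U,L)$ is injective, and it is $\mathfrak{sl}_2$-equivariant here. So this determines $c^{1,1}$.

\emph{Conclusion.} For $x,x'\in\g$, evaluating $(x\otimes x')s$ gives $-\tr_V(xx')$. So each term of $\varepsilon(c)$ involving $\Omega$ is a rational multiple of one of the integers $\dim\s$, $\dim(\g^e)^\pi$ and $\dim H^1(X,j_*\g^e)$. The remaining terms add up to $2\tr_V(\mu_P)$.
\end{proof}

\section{Infinitesimal characters and finiteness}\label{finite}

\subsection{The enveloping algebra}
For $P,P'\in\A$ put $\mathbb A(P,P')=\Hom(P,\OO(S)\star P')$. These are rational representations of $S$, equipped with a composition law, and
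\[\Hom(W\star P,W'\star P')=\big(\Hom(W,W')\otimes\mathbb A(P,P')\big)^S.\]
Decompose $\End V=\s\oplus\s^\perp$ for the trace form. Accordingly write
\[\mu_P=(1\otimes\mathsf m)(\Omega_\s)+z,\qquad\mathsf m:\s\to\mathbb A(P,P).\]
Naturality of $\mu$ and Proposition \ref{shift} say two things. The coefficients of $z$ commute with $\mathbb A$, and
\[\mathsf m(x)a-a\,\mathsf m(x)=x\cdot a\qquad(x\in\s,\ a\in\mathbb A).\]
As $\mathsf m$ is equivariant, it is therefore a morphism of Lie algebras. It also follows that the coefficients of $z$ are $S^0$-invariant.

Let $\A^0$ be the Karoubian envelope of the category with the same objects as $\A$ and morphisms $\mathbb A^{S^0}$. It is semisimple and carries an action of $\Rep(S^0)$. The functor $\A\to\A^0$ has an adjoint $\iota$, and $\iota P=\OO(S/S^0)\star P$ for $P\in\A$.

Through $\mathsf m$, a simple $P\in\A^0$ has an infinitesimal character. It is a Weyl group orbit in $\mathfrak t^*$, where $\mathfrak t\subset\s$ is a Cartan subalgebra.

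Fix a $\Q$-linear injection $\re:\Ql\to\mathbb R$ with $\re1=1$. Apply it to $\mathfrak t^*$ using the character lattice. Let $\Lambda(P)$ be the unique point of the orbit for which $\re\Lambda(P)$ is dominant.

We use the following facts from \cite[\S3]{BG} and \cite[\S\S7.11--7.12, 10.5--10.8]{Hu}. They concern the functors $W\otimes-$ on $\s$-modules with infinitesimal character $\Lambda$, where $\re\Lambda$ is dominant.
\begin{itemize}
\item Natural transformations between them are given by the invariants in $\Hom(W,W')\otimes U(\s)_\Lambda$.
\item The infinitesimal characters occurring in $W\otimes-$ are the $\Lambda+\kappa$, with $\kappa$ a weight of $W$.
\item As $W$ varies, only finitely many indecomposable summands have a given infinitesimal character.
\item Let $W_\lambda$ be irreducible of highest weight $\lambda$. The summand $T_\lambda$ of $W_\lambda\otimes-$ with infinitesimal character $\Lambda+\lambda$ is indecomposable. Its composite with the adjoint translation is a nonzero finite sum of copies of the identity.
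\end{itemize}
By the first fact, these functors and their summands can be applied to a simple $P\in\A^0$ with $\Lambda(P)=\Lambda$.

\begin{lem}\label{transl}
(a) The objects $W\star P$, $W\in\Rep(S^0)$, contain altogether finitely many simple objects with a given infinitesimal character.

(b) $T_\lambda P$ is simple. If $\Lambda(P)=\Lambda(P')$ and $T_\lambda P\simeq T_\lambda P'$, then $P\simeq P'$.
\end{lem}
\begin{proof}
Part (a) follows from the third fact. For (b), the fourth fact and adjunction give $\Hom(T_\lambda P,T_\lambda P')=\End(T_\lambda)\otimes\Hom(P,P')$. So $\End(T_\lambda P)$ is both local and semisimple.
\end{proof}

\subsection{The bound given by hard Lefschetz}
Let $Y^0\subset Y$ be a quasi-compact open substack. A sheaf \emph{meets} $Y^0$ if its restriction to $Y^0$ is nonzero. An object $P\in\A^0$ meets $Y^0$ if $\iota P$ does.

There is $t_0=t_0(Y^0)$ such that $\xi+t\eta$ is ample relative to $Y^0$ for all rational $t>t_0$, on the part of $\mathrm{Hk}_J$ bounded by $V$.

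\begin{lem}\label{bound}
For $1\le i\le k$, let $P_i,P_i'\in\A$ be simple, with $P_i'$ meeting $Y^0$. Let $r_i$ be an eigenvalue of $\mu$ on $\Hom(P_i',V\star P_i)$. If $r=\sum r_i$ is rational, then $r\ge-kt_0$.
\end{lem}
\begin{proof}
Choose an eigenvector $a_i$ for $r_i$ in the $P_i'$-isotypic part of $\gr^0M(P_i)$ which is a lowest weight vector, of weight $-w_i$ say. Lift it by the splitting of \eqref{mu}. Then $(\xi-r_i\eta)^{w_i+1}a_i=0$.

Consider the $k$-fold fibre power of $\mathrm{Hk}_J$ over $X$. The product of the $\mathcal G(P_i)$ maps to the middle extension of its restriction over $U$, because its fibres over $N$ lie in negative perverse degree.

So $a_1\cup\dots\cup a_k$ gives a class $a$ in the $\boxtimes P_i'$-isotypic part of the perverse direct image of this middle extension on $Y^k$. It is nonzero, as one sees on the fibre at $y$. With $w=\sum w_i$, it lies $w+1$ degrees below the middle. By the multinomial formula,
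\[\Big(\sum_i\xi_i-r\eta\Big)^{w+1}a=0.\]
If $-r>kt_0$, the class in parentheses is ample relative to $(Y^0)^k$. This contradicts hard Lefschetz.
\end{proof}

\begin{prop}\label{fin}
There is a simple $P_1\in\A$ with $h(P_1)\neq0$ such that the objects $W\star P_1$, $W\in\Rep(S)$, contain altogether finitely many simple sheaves meeting any given $Y^0$.
\end{prop}
\begin{proof}
Take $J$ and $P$ from Proposition \ref{trace}. We first prove the finiteness statement for $P$. Let $\mathcal B$ be the set of simple objects of $\A^0$ generated under $\Rep(S^0)$ by one summand of $P$.

On $\mathcal B$, the operator $z$ is a fixed element of $\End_{S^0}(V)$. Its trace is $\tr_V(\mu_P)\in\Q$. Write $V=\bigoplus V_i$ with $V_i$ irreducible for $S^0$, so that $z$ is triangular with diagonal entries $z_i$. Choose an involution $i\mapsto i'$ with $V_{i'}\simeq V_i^*$.

If $Q,Q'\in\mathcal B$ and $Q'\subset V_i\star Q$, then $\mu$ has on $\Hom(Q',V\star Q)$ the eigenvalue
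\begin{equation}\label{eigen}
z_i+\tfrac12\big(\langle\Lambda(Q'),\Lambda(Q')\rangle-\langle\Lambda(Q),\Lambda(Q)\rangle-c_i\big).
\end{equation}
The form is the one defined by $\Omega_\s$, and $c_i\in\Q$ is the Casimir eigenvalue of $V_i$. By adjunction, \eqref{eigen} is also an eigenvalue on $\Hom(P',V\star\iota Q)$, for every constituent $P'$ of $\iota Q'$.

The $\Lambda(Q)$ lie in finitely many cosets of the character lattice. So the numbers \eqref{eigen} fall into finitely many classes in $\Ql/\Q$.

The monoid generated by these classes is a group. Indeed, adding to \eqref{eigen} the eigenvalue for $Q\subset V_{i'}\star Q'$ gives $z_i+z_{i'}$ modulo $\Q$. Moreover $\sum_i\dim V_i\,(z_i+z_{i'})=2\tr z\in\Q$.

Thus for each class we can fix finitely many auxiliary eigenvalues whose sum lies in the opposite class. Lemma \ref{bound} then shows that $\re$ of \eqref{eigen} is bounded below, as long as $Q'$ meets a fixed quasi-compact open.

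Let $Q\in\mathcal B$ meet $Y^0$. Let $\lambda$ be the highest weight of $V_i$, and put $Q'=T_\lambda Q$. As $Q\subset V\star Q'$, the object $Q'$ meets a quasi-compact open depending only on $Y^0$.

Apply the lower bound to $Q'\subset V_i\star Q$ and to $Q\subset V_{i'}\star Q'$. It shows that $|\langle\re\Lambda(Q),\lambda\rangle|$ is bounded. Since $V$ is faithful and self-dual, $\re\Lambda(Q)$ is bounded. So $\Lambda(Q)$ takes finitely many values, and Lemma \ref{transl}(a) gives the finiteness statement for $P$.

As $P$ is not null, some constituent $P_1$ of some $d*H_{W,y}P$ has $h(P_1)\neq0$. Any simple constituent of a $W'\star P_1$ is a constituent of $d*P'$, with $P'$ in the subcategory generated by $P$. If it meets $Y^0$, then $P'$ meets a fixed larger quasi-compact open. There are finitely many such $P'$, and each $d*P'$ has finitely many constituents meeting $Y^0$.
\end{proof}

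\section{End of the proof}\label{end}

\subsection{The action of Frobenius}
Replace $\A$ by the subcategory generated under $\Rep(S)$ by the sheaf $P_1$ of Proposition \ref{fin}. It is stable under Frobenius.

We now use the operators $\mu$ and $\mathsf m$ for $J=\emptyset$, with $\mathcal L_\emptyset$ defined over $\Fq$. They are Frobenius-equivariant, since Frobenius scales $\xi$ and $\eta$ by the same factor.

Let $\mathsf K$ be the direct sum of the lines $\Hom(\Fr^*P,P)$, over the Frobenius-fixed simple $P\in\A$. Every Weil object of $\A$ has a class in $\mathsf K$. By Proposition \ref{fin}, $h$ is a nonzero linear form on $\mathsf K$ with finite support.

Regard $\varphi$ as a $\hG$-local system with an action of $SL_2$. Frobenius pulls back the local system and rescales $e$ by the Tate twist. Since $\varphi$ is determined by $\A$, the $S$-bitorsor $\mathcal T=\mathrm{Isom}(\Fr^*\varphi,\varphi)$ is nonempty.

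Each $g\in\mathcal T$ extends $\varphi|_\pi$ to a morphism $\sigma_g$ on the Weil group. It has the form $\sigma_{\psi_g}$, where $\psi_g$ extends $\varphi$. The centralizer of $\psi_g$ is the fixed group $S^g$.

A Frobenius-equivariant object of $\Rep(S)$ acts on $\mathsf K$ through its twisted character, a function on $\mathcal T$. This makes $\mathsf K$ a module over $\OO(\mathcal T)^S$.

Apply Proposition \ref{action} with one leg at each geometric point above $x\in|U|$. It shows that $T_x$ acts by the function
\[f_x(g)=\tr\big(\sigma_{g\,\varphi(1,-1)}(\Fr_x),V\big).\]
The central element $\varphi(1,-1)\in S$ accounts for the signs of the perverse degrees. So $h$ is killed by $f_x-\tr(\Fr_x,\rho)$ for every $x$.

\subsection{Finitely supported forms are torsion-free}
Choose $g\in\mathcal T$ which induces on $S^0$ an automorphism $\theta$ of finite order preserving a pinning. Every component of $\mathcal T$ contains such a point.

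This choice makes Frobenius act on $\A^0$. It defines a module $\mathsf K^0$ over $\OO(S^0g)^{S^0}$, with the finitely supported linear form $h^0=h\circ\iota$.

On $\mathsf K$, the composite $\A\to\A^0\to\A$ acts by a positive multiple of the characteristic function of the components conjugate to $S^0g$. So we can choose the component so that $h^0\neq0$.

\begin{lem}\label{free}
No nonzero $f\in\OO(S^0g)^{S^0}$ kills $h^0$.
\end{lem}
\begin{proof}
Write $f=\sum a_\kappa\chi_\kappa$. Here $\kappa$ runs through the $\theta$-fixed dominant weights, and $\chi_\kappa$ is a twisted character of $W_\kappa^*$.

Fix a real linear form $l$, positive on positive roots and injective on the character lattice. Let $\lambda$ maximize $l$ among the weights with $a_\lambda\ne0$. Let $Q$ maximize $l(\re\Lambda(Q))$ in the support of $h^0$. The object $T_\lambda Q$ is simple and fixed by Frobenius.

Suppose $a_\kappa\neq0$, and that some $Q'$ in the support of $h^0$ occurs in $W_\kappa^*\star T_\lambda Q$. Then $T_\lambda Q\subset W_\kappa\star Q'$. So
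\[\Lambda(Q)+\lambda=w\Lambda(Q')+\kappa'\]
for a Weyl group element $w$ and a weight $\kappa'$ of $W_\kappa$.

Applying $l\circ\re$ forces $\kappa'=\kappa=\lambda$, and then $\Lambda(Q')=\Lambda(Q)$. By Lemma \ref{transl}(b), $Q'\simeq Q$ and the multiplicity is one. Hence $h^0(f\cdot T_\lambda Q)$ is a nonzero multiple of $a_\lambda h^0(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
By Lemma \ref{free}, each $f_x$ is constant on $S^0g$, equal to $\tr(\Fr_x,\rho)$. Replace $g$ by $g\,\varphi(1,-1)$. By Chebotarev's theorem, $\Ad\sigma_{g'}$ then has semisimplification $\rho$ for every $g'\in S^0g$.

The group $S^g$ is reductive. If it were infinite, it would contain a nontrivial torus. For $t$ in this torus we have $\sigma_{tg}=\sigma_g\cdot t^{\deg}$, and the eigenvalues of $\Ad\sigma_{tg}(\Fr_x)$ would vary with $t$. So $S^g$, the centralizer of $\psi_g$, is finite.

By \cite[1.3.8--1.3.12]{De}, a positive power of $\psi_g(\Fr)$ is the product of an element of this centralizer and an element of the geometric monodromy group. Hence $\psi_g(\Fr)$ acts on $\g^\pi$ with finite order.

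It follows that $m_i(\rho)$ is the dimension of the space of $SL_2$-weight $2i$ in the invariants of the Weil group, acting on $\g$ through $\psi_g$. So $m_0(\rho)-m_1(\rho)$ is the number of trivial $SL_2$-summands in these invariants. This number is $\dim S^g=0$.
\end{proof}

\begin{thebibliography}{AGKRRV}
\bibitem[AB]{AB} S.~Arkhipov, R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).
\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906; \emph{Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Be]{Be} R.~Bezrukavnikov, \emph{On tensor categories attached to cells in affine Weyl groups}, Adv. Stud. Pure Math. 40 (2004).
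\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).
\bibitem[BG]{BG} J.~Bernstein, S.~Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).
\bibitem[CH]{CH} D.~Ciubotaru, M.~Harris, \emph{On the generalized Ramanujan and Arthur conjectures over function fields}, arXiv:2311.15300.
\bibitem[De1]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[De2]{De2} P.~Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, Proc. Sympos. Pure Math. 55 (1994).
\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).
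\bibitem[GL]{GL} A.~Genestier, V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
\bibitem[GLR]{GLR} D.~Gaitsgory, V.~Lafforgue, S.~Raskin, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.
\bibitem[Hu]{Hu} J.~Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mathcal O$}, AMS, 2008.
\bibitem[Ka]{Ka} N.~Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Studies 159, 2005.
\bibitem[LL]{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[Lu]{Lu} G.~Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).
\bibitem[LZ]{LZ} V.~Lafforgue, X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.
\bibitem[MW]{MW} C.~M\oe glin, J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
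\bibitem[O1]{O1} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Global Arthur enhancements of cuspidal excursion parameters}, preprint, 2026, github.com/openai/math.
\bibitem[ST]{ST} W.~Sawin, N.~Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).
\bibitem[Su]{Su} S.~Sun, \emph{Decomposition theorem for perverse sheaves on Artin stacks over finite fields}, Duke Math. J. 161 (2012).
\bibitem[VL]{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Xu]{Xu} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.
\end{thebibliography}
\end{document}
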